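\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\D{\partial}
\def\eps{\epsilon}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cK{\mathcal K}
\def\bP{\bar\Phi}

\title{Corner formation for the surface quasi-geostrophic front equation and its generalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the surface quasi-geostrophic (SQG) front equation, and of the generalized SQG front equation for every $1\le\alpha<2$, which develop a corner in finite time. They are self-similar graphs of arbitrarily small slope, and every sufficiently flat corner is attained. Reversing time, each such corner, which lies at the scaling regularity, generates a global solution that is instantly smooth. Self-similar singular fronts were previously known for $\frac74<\alpha<2$. The main ingredient is a flux estimate which controls the amplitude of the oscillatory tail of the profile without any information on its nonlinear phase.
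\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The generalized surface quasi-geostrophic (gSQG) equations describe a scalar on $\R^2$ carried by the velocity that it induces,
\[
\theta_t+\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta\cdot\nabla\theta=0,\qquad \alpha\in[0,2).
\]
They include the Euler equation, $\alpha=0$, and the SQG equation, $\alpha=1$. A front is a solution taking two constant values, separated by the graph of a function $\varphi(t,\cdot)$. Once the jump is normalized, the graph evolves by
\begin{equation}\label{front}
\varphi_t=\cL[\varphi]\varphi_x,\qquad
\cL[\varphi]f(x)=\int\frac{f(x)-f(x')}{\big((x-x')^2+(\varphi(x)-\varphi(x'))^2\big)^{\alpha/2}}\,dx'.
\end{equation}
Separating the linear part gives the quasilinear dispersive equation of order $\alpha$ studied by Ai-Avadanei \cite{AA}.

We work with $\alpha\in[1,2)$ and with fronts whose slopes have limits $a_\pm$ at $\pm\infty$. For $\alpha=1$ the integral in \eqref{front} diverges logarithmically, by a term which represents a rigid translation. Following Hunter-Shu \cite{HS}, we remove this term and set
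\begin{equation}\label{renorm}
\cL[\varphi]\varphi_x=\lim_{L\to\infty}\Big(\int_{-L}^L(\cdots)\,dx'-(e_1\varphi_x-e_2)\log L\Big),\qquad
(e_1,e_2)=\sum_\pm\frac{(1,a_\pm)}{(1+a_\pm^2)^{1/2}}.
\end{equation}
For $a_\pm=0$ this is the usual SQG front equation in a moving frame. The scaling $(t,x,\varphi)\to(\kappa^\alpha t,\kappa x,\kappa\varphi)$ preserves \eqref{front}, up to such a change of frame when $\alpha=1$. The critical Sobolev space is $\dot H^{3/2}$, and the scale invariant data are the corners
\begin{equation}\label{corner}
\varphi_0(x)=a_-\min(x,0)+a_+\max(x,0).
\end{equation}

\medskip

The local theory for fronts and patches goes back to Rodrigo \cite{Rodrigo}, Gancedo \cite{Gancedo} and Chae-Constantin-C\'ordoba-Gancedo-Wu \cite{CCCGW}. For SQG patches it has recently reached $H^2$ in the work of Chen-Sun \cite{ChenSun}. Small localized fronts exist globally, as shown by C\'ordoba-G\'omez-Serrano-Ionescu \cite{CGI} for $\alpha\in(1,2)$ and by Hunter-Shu-Zhang \cite{HSZ} for $\alpha=1$. Ai-Avadanei \cite{AA,AA2} brought the local theory to $\frac\alpha2$ derivatives above scaling, with an arbitrarily small loss when $\alpha=1$, and the global theory to $H^s$ with $s>\alpha+2$. None of these results applies to \eqref{corner}.

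Whether a smooth interface can become singular is a central question in the subject. The simulations of C\'ordoba-Fontelos-Mancho-Rodrigo \cite{CFMR} and Scott-Dritschel \cite{SD} indicate self-similar corner formation for SQG patches. For small $\alpha$, singularities were constructed in the half-plane by Kiselev-Ryzhik-Yao-Zlato\v s \cite{KRYZ} and Gancedo-Patel \cite{GP}, and for touching patches in the plane by Jeon-Zlato\v s \cite{JZ}. Patches with corner-like initial data were studied by Jeon-Jeong \cite{JJ}. The closest earlier work is that of G\'omez-Serrano-Pasquariello \cite{GSP}, who constructed self-similar fronts that become singular in finite time for $\frac74<\alpha<2$.

In this paper we treat the whole range $1\le\alpha<2$, and in particular the SQG equation itself. We obtain
\begin{itemize}
\item smooth fronts of arbitrarily small slope which form a corner in finite time, and
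\item global, instantly smooth solutions for all small scale invariant data.
\end{itemize}

\subsection{Main results}

\begin{theorem}\label{t:main}
Let $\alpha\in[1,2)$. There is $\eps>0$ such that, whenever $|a_\pm|\le\eps$, there exists $\varphi\in C(\R\times\R)$ with the following properties.
\begin{enumerate}[a)]
\item For $t\ne0$, $\varphi$ is $C^\infty$ and solves \eqref{front}, and $|\varphi_x|\lesssim|a_-|+|a_+|$.
\item $\varphi(0)$ is the corner \eqref{corner}. As $t\to0$, we have $\varphi_x(t)\to\varphi_0'$ uniformly outside any neighborhood of $x=0$.
\item If $a_-\ne a_+$, then $\liminf_{t\to0}|t|^{1/\alpha}\|\varphi_{xx}(t)\|_{L^\infty(-1,1)}>0$.
\end{enumerate}
\end{theorem}

The solutions are self-similar on each side of $t=0$. Their profiles solve
\begin{equation}\label{profile}
\cL[\Phi]\Phi'=x\Phi'-\Phi ,
\end{equation}
and Theorem~\ref{t:main} follows from the next result.

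\begin{theorem}\label{t:profile}
Let $\alpha\in[1,2)$. There are $\eps,\gamma>0$ such that for $|a_\pm|\le\eps$, equation \eqref{profile} has a solution $\Phi\in C^\infty(\R)$ with
\[
\sup_{x}\frac{|\Phi-\varphi_0|}{\log(2+|x|)}+\sup_{x\ne0}\,\langle x\rangle^{\frac12}|\Phi'-\varphi_0'|+[\Phi']_{C^\gamma}\lesssim|a_+-a_-|.
\]
\end{theorem}

\begin{remark}
The corner is produced by short waves arriving from spatial infinity, as in the dispersive blow-up of Bona-Saut \cite{BS}. For $t\ne0$ our fronts are smooth and uniformly $C^{1,\gamma}$, but they do not belong to the Sobolev spaces of \cite{AA}. Already the linear profile has unbounded curvature as $x\to+\infty$. Thus we do not prove blow-up from Sobolev data, and the mechanism differs from the collisions seen in \cite{CFMR}. We also make no claim of uniqueness.
\end{remark}

\begin{remark}
The range $\alpha\ge1$ is exactly the one in which the group velocity is unbounded at high frequency. For $0<\alpha<1$, the linear evolution of a corner is not smooth at any time, and we do not consider that case.
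\end{remark}

Corner solutions of this type are known for the binormal flow, by Guti\'errez-Rivas-Vega \cite{GRV}, and for the geometric mKdV flow, by Perelman-Vega \cite{PV}. In those problems the profile solves an ordinary differential equation.

The difficulty with \eqref{profile} lies at $x=+\infty$. There the profile oscillates at a frequency $\lambda(x)$ which grows like $x^{1/(\alpha-1)}$, or exponentially in the SQG case. Formally, the drift generated by the corner changes the phase of these oscillations by a positive power of $\lambda$, so the tail is not a perturbation of the linear one. Moreover, the control norm $\|\Phi'\|_{B^{\alpha/2}_{\infty,2}}$ in the energy estimates of \cite{AA} is infinite for the linear profile.

We therefore estimate the amplitude and ignore the phase. Let $w$ be the oscillatory part of $\Phi$ and let $b$ be a weight. We test the equation with the primitive of $bw'+(1-\frac\alpha2)b'w$. The coefficient $1-\frac\alpha2$ makes the leading contribution of the dispersion cancel, and the variational structure of the nonlinearity prevents a loss of derivatives. The result is an approximate transport equation for $w^2$. It remains valid on intervals whose length is a negative power of $\lambda$, and this is what allows us to bound the slope. The idea is a stationary form of Kato's local smoothing argument \cite{Kato}, with a multiplier of Pohozaev type.

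Away from the frequency $\lambda(x)$ the equation is elliptic. At high frequency we use a nonlinear maximum principle in the spirit of Constantin-Vicol \cite{CV}. We then pass from a priori bounds to existence by degree theory, as Jia-\v Sver\'ak \cite{JS} did for self-similar Navier-Stokes flows.

\subsection{Outline of the paper}
Section~\ref{s:not} fixes the notation and the norm in which the profile is measured. In Section~\ref{s:eq} we regularize \eqref{profile} and solve the linear problem. Section~\ref{s:ell} contains the elliptic estimates. In Section~\ref{s:flux} we prove the flux estimate and deduce an a priori bound which is uniform in the regularization. Both theorems are proved in Section~\ref{s:ex}.

\section{Notations and classical estimates}\label{s:not}

We write $\sigma=\alpha-1\in[0,1)$, $u=\Phi'$ and
\[
x'=x+y,\qquad \Delta^yf(x)=f(x+y)-f(x),\qquad \delta^yf=y^{-1}\Delta^yf.
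\]
Let $G$ be the function with $G''(s)=(1+s^2)^{-\alpha/2}-1$ and $G(0)=G'(0)=0$. It vanishes to fourth order at $0$. Implicit constants may depend on $\alpha$.

\subsection{Frequency localization}
Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For real $\nu>0$ put
\[
P_{\le\nu}=\chi(D/\nu),\qquad P_{>\nu}=1-P_{\le\nu},\qquad P_\nu=P_{\le\nu}-P_{\le\nu/2}.
\]
A \emph{bump} at frequency $\nu$, centered at $x_0$, is a function $\phi$ with Fourier support in $\{|\xi|\approx\nu\}$ such that $|\phi(x)|\lesssim_n\nu\langle\nu(x-x_0)\rangle^{-n}$ for all $n$. Then $\nu^{-1}\phi'$, $\nu\D^{-1}\phi$ and $\nu(x-x_0)\phi$ are bumps as well.

For the Zygmund spaces we have $|\langle f,\phi\rangle|\lesssim\nu^{-s}\|f\|_{C^s_*}$. For $s>0$, the spaces $C^s_*$ and $H^s\cap L^\infty$ are algebras. They are pre served by composition with smooth functions vanishing at $0$, with the usual tame bounds \cite[Chapter 2]{BCD}. We call these the Moser estimates.

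\subsection{The linear operator}
Let $\cK(y,z)=(1-\chi(y))(y^2+z^2)^{-\alpha/2}$. For bounded $u\in C^1$, define
\begin{equation}\label{L0}
\cL_0u=-\int\frac{\chi(y)}{|y|^\alpha}\Delta^yu\,dy-W_0,\qquad
W_0(x)=\int\big(\cK(x-x',0)-\cK(-x',0)\big)u(x')\,dx'.
\end{equation}
Modulo constants, $\cL_0$ is the Fourier multiplier with symbol
\[
m(\xi)=c_\alpha|\xi|^\sigma+\text{const}\quad(\alpha>1,\ c_\alpha>0),\qquad m(\xi)=2\log|\xi|+\text{const}\quad(\alpha=1).
\]
In both cases $c_0:=\xi m'(\xi)-\sigma m(\xi)$ is a constant.

\subsection{Weights and norms}
Fix a large $x_*\ge100$, depending only on $\alpha$. For $x\ge x_*$ define $\lambda(x)>0$ by $m(\lambda(x))=x$, and for $x\le x_*$ let $\lambda(x)=\lambda(x_*)$. For $x>x_*$ we have
\begin{equation}\label{g}
g(x):=\sigma x+c_0=\lambda m'(\lambda)\approx\lambda^\sigma,\qquad g\lambda'=\lambda .
\end{equation}
In particular $\log\lambda$ is Lipschitz, so the following weights are essentially constant on intervals of bounded length. With $N=100$ and $\eta=10^{-4}$, set
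\[
\Lambda=\lambda^{1+\eta},\qquad \mu=\lambda^{(\frac52+\sigma)/N},\qquad \ell=\mu^{-\frac14},\qquad A=\lambda^{-\frac{3+\sigma-\eta}2},\qquad c_\nu=\nu^{-N}+\nu^N\mu^{-2N}.
\]
Note that $\mu\le\lambda^{0.035}$, $\ell\le\lambda^{-60\eta}$ and $\mu^{-N}\le A$. The frequency $\mu$ separates the mean part of the profile from the wave, and $A$ is slightly larger than the amplitude of the linear wave.

Let $w^\sharp(x)=(P_{>\mu(x)}\Phi)(x)$. Our seminorm is $\|\Phi\|_X=X_1+X_2+X_3$, where
\[
X_1=\sup_x\big(|u|+\Lambda^{-1}|u'|\big),\qquad X_2=\sup_{x}\sup_{\nu\ge1}\frac{|P_\nu\Phi(x)|}{c_\nu(x)},
\]
\[
X_3^2=\sup_x\frac1{A(x)^2\ell(x)}\int_{|x'-x|\le\ell(x)}w^\sharp(x')^2\,dx'.
\]
If $\phi$ is a bump at frequency $\nu\gtrsim1$, centered within a bounded distance of $x_0$, then
\begin{equation}\label{bump}
|\langle\Phi,\phi\rangle|\lesssim c_\nu(x_0)\|\Phi\|_X .
\end{equation}
Indeed, only the pieces $P_{\nu'}\Phi$ with $\nu'\approx\nu$ contribute. Near $x_0$ they are controlled by $X_2$. Elsewhere they are $O(\|u\|_{L^\infty})$, while $\phi=O(\nu^{-\infty})$ in $L^1$.

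When working near a point $x_0$, we call an error \emph{negligible} if it gains an arbitrary power of $\lambda(x_0)^{-1}$. At distance $\gtrsim1$, the kernels of multipliers at frequencies $\gtrsim\mu$ yield negligible errors when applied to functions bounded by a polynomial in $x$ and $\lambda(x_0)$. We use this to localize Bernstein's inequalities.

\section{The profile equation}\label{s:eq}

Until the last section we take $a_-=a$ and $a_+=0$. The general case will follow by a rotation.

\subsection{The far field}
For a Lipschitz function $\Phi$, define
\[
(U,W)(x,z)=\int\big(\cK(x-x',z-\Phi(x'))-\cK(-x',\Phi(0)-\Phi(x'))\big)\,(1,u(x'))\,dx'.
\]
Because of the subtraction, the integral converges absolutely, even for $\alpha=1$. We will solve
\begin{equation}\label{gauge}
xu-\Phi=-\int\frac{\chi(y)}{|y|^\alpha}\big(1+G''(\delta^y\Phi)\big)\Delta^yu\,dy+U(x,\Phi)u-W(x,\Phi),
\end{equation}
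which becomes \eqref{profile} after a translation of the graph.

We have $U_x+W_z=-\int\frac{d}{dx'}\cK(x-x',z-\Phi(x'))\,dx'=0$. Hence there is a unique function $\Psi(x,z)$ with
\[
\Psi_z=U,\qquad \Psi_x=W_0-W,\qquad \Psi(0,\Phi(0))=0 .
\]
For $R\ge10$ and $\tau\in[0,1]$ let $\Psi_R=\tau\chi(x/R)\Psi$. Put $\Gamma(x)=\log(2+|x|)$ if $\alpha=1$, and $\Gamma=1$ if $\alpha>1$.

\begin{lemma}\label{l:far}
Suppose $\|u\|_{L^\infty}\le M\le1$ and $|z-\Phi(x)|\lesssim M$. Then, uniformly in $R$ and $\tau$,
\[
|\D_x\Psi_R|\lesssim M^3\Gamma,\qquad|\D_z\Psi_R|\lesssim M^2\Gamma,\qquad|\D_x^i\D_z^j\Psi_R|\lesssim_{i,j}M^{(3-j)_+}\quad(i+j\ge2).
\]
Also $|W_0|\lesssim\Gamma\|u\|_{L^\infty}$, and $|\D^jW_0|\lesssim_j\|u\|_{L^\infty}$ for $j\ge1$.
\end{lemma}

\begin{proof}
Since $\int(\cK(x-x',0)-\cK(-x',0))\,dx'=0$, the functions $U$ and $W-W_0$ are given by the formula for $(U,W)$ with $\cK$ replaced by $\cK(y,z)-\cK(y,0)$. For $|z|\lesssim M|y|$,
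\[
|\D_y^i\D_z^j(\cK(y,z)-\cK(y,0))|\lesssim M^{(2-j)_+}\langle y\rangle^{-\alpha-i-j}.
\]
This bounds all derivatives of $U$ and $W-W_0$. For the functions themselves, we estimate the two kernels separately on $|x'|\le2\langle x\rangle$ and use the mean value theorem elsewhere. This gives $|U|\lesssim M^2\Gamma$ and $|W-W_0|\lesssim M^3\Gamma$, and hence $|\Psi|\lesssim M^3\langle x\rangle\Gamma$. Each derivative of $\chi(x/R)$ gains a factor $\langle x\rangle^{-1}$, so the bounds for $\Psi_R$ follow. The same argument applies to $W_0$.
\end{proof}

\subsection{The regularized equation}
Consider the cutoff
\[
h=\tau\,\chi\Big(\frac{x+x'}{2R}\Big)\chi(y)\big(1-\chi(Ry)\big),
\]
which is symmetric in $x$ and $x'$. Set
\[
\cN(f)=-\int h\,|y|^{-\alpha}\,y\,G'(\delta^yf)\,dy+\Psi_R(x,f(x)).
\]
Here $\Psi_R$ is always the function constructed from $\Phi$, even when $f\ne\Phi$. The regularized equation is
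\begin{equation}\label{reg}
xu-\Phi-\cL_0u=\D_x\cN(\Phi).
\end{equation}
Its right-hand side is supported in $[-R-1,R+1]$. For $\tau=1$ and $R=\infty$ we recover \eqref{gauge}. Symmetrizing in $x$ and $x'$ gives the variational form
\begin{equation}\label{weak}
\langle\cN(f),\zeta\rangle=\frac12\iint h\,|y|^{2-\alpha}G'(\delta^yf)\,\delta^y\zeta\,dx\,dy+\int\Psi_R(x,f)\zeta\,dx .
\end{equation}

\subsection{The linear equation}
Let $J=10/\eta$, and let $s\ge J+10$ be an integer. Denote by $H^s_R$ the space of real $H^s$ functions supported in $[-R-1,R+1]$.

\begin{lemma}\label{l:lin}
For $a\in\R$ and $f\in H^s_R$, the equation $xu-\Phi-\cL_0u=f$ has a real solution $\Phi_f$, linear in $(a,f)$, such that:
\begin{enumerate}[a)]
\item $\|\Phi_f\|_X\lesssim|a|+\|f\|_{H^s}$.
\item $u\in C^{s-5}$, $u(-\infty)=a$ and $u(+\infty)=0$. Moreover $\Lambda^{-j}\D^ju\to0$ at $\pm\infty$ for $1\le j\le s-5$.
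\item For every bounded interval $I$, the map $f\mapsto u$ is compact from $H^s_R$ to $H^s(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The differentiated equation is $(x-m(D))u'=f'$. With $\Omega(\xi)=\int_0^\xi m$, it is solved by
\[
\widehat{u'}(\xi)=e^{-i\Omega(\xi)}\Big(-a+\int_0^\xi e^{i\Omega(\xi')}\xi'\hat f(\xi')\,d\xi'\Big).
\]
The Fourier transform of $P_{\le1}u'$ is in $H^1$, so $P_{\le1}u'\in L^1$, with integral $-a$. We let $P_{\le1}u$ be the primitive which vanishes at $+\infty$.

As $\xi\to\pm\infty$, the bracket above equals $\beta_\pm+O(|\xi|^{2-s}\|f\|_{H^s})$ for some constants $\beta_\pm$. The remainder contributes to $P_{>1}u$ a function which vanishes at infinity together with $s-5$ derivatives. It contributes $O(\nu^{-N})$ to $P_\nu\Phi$, which is acceptable since $\mu^{-N}\le A$.

The main term contributes to $\D^jP_\nu\Phi$ the oscillatory integrals
\[
\beta_\pm\int_{\pm\xi>0}e^{i(x\xi-\Omega(\xi))}\xi^{j-2}\psi(\xi/\nu)\,d\xi,
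\]
with $\psi$ an annular cutoff. Each tends to $0$ as $|x|\to\infty$. Since $|\Omega''|\approx\nu^{\sigma-1}$, van der Corput's lemma bounds them by $|\beta_\pm|\nu^{j-(3+\sigma)/2}$. If $\nu$ is large and not comparable to $\lambda(x)$, then $|x-m(\xi)|\gtrsim\nu^\sigma$, and integration by parts gives $O(|\beta_\pm|\nu^{-\infty})$. Summation proves a) and b). The function $\Phi_f=xu-\cL_0u-f$ has derivative $u$, so it is the required solution.

For c), observe that on bounded intervals and for large $\xi$, the symbol $(m(\xi)-x)^{-1}$ belongs to $S^0_{1,0}$ and tends to zero. It inverts $m(D)-x$ locally, modulo an operator of order $-1$. The values of the bounded function $u$ at a distance contribute smooth terms. Hence $u\in H^s_{loc}$, with compact dependence on $f$.
\end{proof}

We call a solution of \eqref{reg} \emph{admissible} if it equals $\Phi_f$ for some $a$ and some $f\in H^s_R$.

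\section{Elliptic estimates}\label{s:ell}

In this section and the next, $\Phi$ is an admissible solution with
\[
M:=\|\Phi\|_X\le\eps_0\ll1 .
\]
All constants are independent of $R$, $\tau$ and $s$.

\subsection{Behavior at infinity}

\begin{lemma}\label{l:growth}
We have $|\Phi(x)-a\min(x,0)|\lesssim M\log(2+|x|)$.
\end{lemma}

\begin{proof}
The integral in \eqref{L0} is the derivative of $\int\chi(y)|y|^{-\alpha}\Delta^y\Phi\,dy=O(M)$. By Lemma~\ref{l:far}, equation \eqref{reg} therefore has the form
\begin{equation}\label{rough}
xu-\Phi=f_1'+f_2,\qquad |f_1|\lesssim M,\qquad |f_2|\lesssim M\Gamma .
\end{equation}
Thus $(\Phi/x)'=x^{-2}(f_1'+f_2)$. For $\pm x\ge1$ we integrate from $x$ to $\pm\infty$, where $\Phi/x\to a_\pm$, and integrate by parts in the first term. For $|x|\le1$ we use $|u|\le M$.
\end{proof}

\subsection{High frequencies}

\begin{proposition}\label{p:high}
If $\eps_0$ is small enough, independently of $j$, then
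\[
|\D^ju|\lesssim_j\|u\|_{L^\infty}\Lambda^j,\qquad 1\le j\le s-6 .
\]
\end{proposition}

\begin{proof}
Let $k=\chi(y)+hG''(\delta^y\Phi)$, so that $k\ge0$ and $|k-\chi|\lesssim M^2\chi$. Expanding the derivative in \eqref{reg} gives
\begin{equation}\label{expanded}
\begin{aligned}
-\int\frac{k}{|y|^\alpha}\Delta^yu\,dy&-\big(x-(\D_z\Psi_R)(x,\Phi)\big)u\\
&=-\Phi+W_0-(\D_x\Psi_R)(x,\Phi)+\int(\D_xh)\frac{yG'(\delta^y\Phi)}{|y|^\alpha}\,dy .
\end{aligned}
\end{equation}
We use induction on $j$. Let $v=\D^ju$. By Lemma~\ref{l:lin}, the maximum of $\Lambda^{-j}|v|$ is attained at some point $x$, and by symmetry we may assume $v(x)>0$. Since $\log\Lambda$ is Lipschitz,
\begin{equation}\label{maxpt}
|v(x+y)|\le(1+C_j|y|)v(x),\qquad|y|\le1 .
\end{equation}
For a small constant $\kappa_j$, put
\[
r=\kappa_j/\Lambda(x),\qquad d=\int\chi(y)\big(1-\chi(y/r)\big)|y|^{-\alpha}\,dy .
\]
We have $d\approx r^{-\sigma}$ if $\alpha>1$, and $d=2\log(1/r)$ if $\alpha=1$. For $\kappa_j$ small, it follows that $d\ge(1+\eta)x$ and that $d$ exceeds any prescribed constant. Also
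\[
r^{-\sigma}+\int_{|y|\le1}|y|^{-\alpha}\min(1,|y|/r)\,dy\lesssim d .
\]
We differentiate \eqref{expanded} $j$ times and evaluate at $x$. A term is called \emph{lower order} if it is $O_{j,\kappa_j}(d\Lambda^j\|u\|_{L^\infty})$. Below, $C$ is independent of $j$, and $C_j$ is independent of $\kappa_j$.

\medskip
i) In the principal term $-\int k|y|^{-\alpha}\Delta^yv\,dy$, insert $1=\chi(y/r)+(1-\chi(y/r))$. By \eqref{maxpt} and $k\ge0$, the first piece is at least $-C_jv(x)$. In the second piece we replace $k$ by $\chi$, with error at most $(CM^2d+C_j)v(x)$. What remains is
\[
d\,v(x)-\int\chi(y)\big(1-\chi(y/r)\big)|y|^{-\alpha}v(x+y)\,dy .
\]
After an integration by parts, the last integral is $O_j(r^{-\alpha}\Lambda^{j-1}\|u\|_{L^\infty})$, which is lower order.

\medskip
ii) The commutator terms are $\int(\D_x^ik)|y|^{-\alpha}\Delta^y\D^{j-i}u\,dy$ for $1\le i\le j$. They involve $v$ in only two ways. For $i=j$ we have the term containing $G'''(\delta^y\Phi)\,\delta^y\D^j\Phi\,\Delta^yu$. Here $\delta^y\D^j\Phi$ is an average of $v$, and $|\Delta^yu|\lesssim M\min(1,\Lambda|y|)$. So this term is at most $(CM^2d+C_j)v(x)$.

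For $i=1<j$ we use $|\D_xk|\lesssim\Lambda$. The region $|y|\le r$ contributes at most
\[
C_j\Lambda r^{2-\alpha}v(x)\le C_j\kappa_jd\,v(x).
\]
The region $|y|\ge r$, and all other commutator terms, are lower order by the induction hypothesis.

\medskip
iii) The last integral in \eqref{expanded} contributes at most $C_jv(x)$ plus lower order terms. By Lemma~\ref{l:far}, the remaining terms equal $-(x+O(M^2\Gamma))v(x)$ plus lower order terms.

\medskip
Together, these give
\[
\big(d-x-CM^2(d+\Gamma(x))-C_j\kappa_jd-C_j\big)v(x)\lesssim_{j,\kappa_j}d\Lambda^j\|u\|_{L^\infty}.
\]
We choose first $\eps_0$ and then $\kappa_j$ small. Since $d\ge(1+\eta)x$, the coefficient on the left is then at least $\eta d/4$, for both signs of $x$.
\end{proof}

\subsection{The mean part and the wave}
Fix $x_0\ge2x_*$ and let $I=[x_0-10,x_0+10]$. In local estimates all weights are evaluated at $x_0$. We decompose
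\[
\Phi=\bP+w,\qquad\bP=P_{\le\mu}\Phi,\qquad \bar u=\bP',\qquad w=P_{>\mu}\Phi .
\]
Globally, $|w|+|w'|\lesssim M$. By \eqref{bump},
\begin{equation}\label{mean}
\|\bar u\|_{C_*^{N-1}(I)}+\mu^{-1}\|\bar u'\|_{C_*^{N-1}(I)}\lesssim M,\qquad\|w-w^\sharp\|_{L^\infty(I)}\lesssim M\mu^{-N}.
\end{equation}
We call $q\ge0$ a \emph{test weight} if $q\lesssim1_{I_0}+\ell^{-1}1_{I_1}$, where $I_0=[x_0-3,x_0+3]$ and $I_1\subset I_0$ is an interval of length $O(\ell)$. Finally, set
\[
\tilde\Lambda=\lambda^{1+2\eta},\qquad \mathcal D=\int_0^1y^{-\alpha}\min(1,\tilde\Lambda y)\,dy\lesssim\min\big(x_0^{1+2\eta},\lambda^{\sigma+3\eta}\big).
\]

\begin{lemma}\label{l:wave}
On $I$ we have
\begin{equation}\label{wpt}
|w|\lesssim M\lambda^{-1},\qquad|w'|\lesssim M\lambda^{-\frac\sigma2-5\eta}.
\end{equation}
For every test weight $q$, uniformly in $|y_0|\le1$ and $0\le r\le1$,
\begin{equation}\label{dir}
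\int q(x+y_0)w^2\,dx\lesssim M^2A^2,\qquad
\iint_{|y|\le1}q(x+ry)\frac{(\Delta^yw)^2}{|y|^\alpha}\,dx\,dy\lesssim M^2A^2\mathcal D .
\end{equation}
\end{lemma}

\begin{proof}
By the definition of $X_3$ and \eqref{mean}, the average of $w^2$ over any interval of length $\ell$ near $x_0$ is $O(M^2A^2)$. This is the first bound in \eqref{dir}.

By Proposition~\ref{p:high} with $j=J$, the function $P_{>\tilde\Lambda}w$ and its derivative are $O(M(\Lambda/\tilde\Lambda)^J)=O(M\lambda^{-10})$ on $I$. For $P_{\le\tilde\Lambda}w$, Bernstein's inequality gives
\[
|\D^iP_{\le\tilde\Lambda}w|\lesssim\tilde\Lambda^i(\tilde\Lambda\ell)^{1/2}MA .
\]
Since $\ell\le\lambda^{-60\eta}$, this proves \eqref{wpt}. Similarly, the averages of $(w')^2$ at scale $\ell$ are $O(\tilde\Lambda^2M^2A^2)$. Hence
\[
\int q(x+ry)(\Delta^yw)^2\,dx\lesssim M^2A^2\min(1,\tilde\Lambda^2y^2),
\]
and we integrate in $y$.
\end{proof}

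\subsection{Low frequencies}

\begin{proposition}\label{p:low}
For $x_0\ge2x_*$ and $1\le\nu\le\mu^2$,
\begin{equation}\label{low}
|P_\nu\Phi(x_0)|\lesssim(x_0^{-1}M+M^3)c_\nu .
\end{equation}
Moreover,
\begin{equation}\label{meandecay}
|\bar u|+|\bar u'|\lesssim Mx_0^{-3/4}\quad\text{on }I .
\end{equation}
\end{proposition}

\begin{proof}
As $x_*$ is large, $|m|\le x_0/2$ on the Fourier support of $P_\nu$. Thus $x_0(x_0-m(D))^{-1}P_\nu$, evaluated at $x_0$, is given by pairing with a bump $\phi$ at frequency $\nu$. Testing \eqref{reg} with $\D^{-1}\phi$, we obtain
\begin{equation}\label{lowid}
x_0P_\nu\Phi(x_0)=\langle\Phi,(x_0-x)\phi-2\D^{-1}\phi\rangle+\langle\cN(\Phi),\phi\rangle .
\end{equation}
The first term on the right is $O(Mc_\nu)$ by \eqref{bump}.

In the second term we may subtract a constant from $\Psi_R$, so that $\Psi_R(x_0,\Phi(x_0))=0$. Then $|\cN(\Phi)|\lesssim M^3\langle x-x_0\rangle^2\log x_0$. We may therefore replace $\phi$ by $\phi_1=\chi(x-x_0)\phi$, with error $O(M^3\nu^{-N}\log x_0)$. We now expand $\cN$ around $\bP$.

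\medskip
i) \emph{The mean part.} By \eqref{mean}, $\|\Delta^y\bar u\|_{C_*^{N-1}}\lesssim M\min(1,\mu|y|)$ near $x_0$. Also
\begin{equation}\label{symb}
\int_{|y|\le1}|y|^{-\alpha}\min(1,\mu^2|y|)\,dy\lesssim x_0 .
\end{equation}
We apply the Moser estimates to $\D_x\cN(\bP)$ for each $y$, and use Lemma~\ref{l:far}. This gives
\[
\|\chi(\cdot-x_0)\cN(\bP)\|_{C_*^N}\lesssim M^3x_0,\qquad\|\chi(\cdot-x_0)\cN(\bP)\|_{C^4}\lesssim M^3\log x_0 .
\]
Therefore $|\langle\cN(\bP),\phi_1\rangle|\lesssim M^3\min(x_0\nu^{-N},\nu^{-4}\log x_0)$.

\medskip
ii) \emph{Terms at least quadratic in $w$.} By \eqref{weak}, \eqref{dir} and $|\phi_1|+|\phi_1'|\lesssim\nu^2$, their contribution is at most a constant times
\[
M\nu^2\cdot M^2A^2\mathcal D\lesssim M^3\mu^4\lambda^{-3+4\eta}\lesssim M^3\lambda^{-5/2}\lesssim M^3x_0\mu^{-N}.
\]

\medskip
iii) \emph{The term linear in $w$.} It equals $\langle Tw,\phi_1\rangle$, where $T$ is the symmetric operator
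\[
Tf=-\int h|y|^{-\alpha}G''(\delta^y\bP)\Delta^yf\,dy+(\D_z\Psi_R)(x,\bP)f .
\]
Let $\nu_1=\max(\nu,\mu)$, $\tilde c_\nu=\nu_1^N\mu^{-2N}\le c_\nu$, and $w_1=P_{\le8\nu_1}w$. Near $x_0$, \eqref{bump} gives $|w_1|+\nu_1^{-1}|w_1'|\lesssim M\tilde c_\nu$. By \eqref{symb}, it follows that $|Tw_1|\lesssim M^3x_0\tilde c_\nu$ there.

For $w-w_1$ we move $T$ onto $\phi_1$. The function $w-w_1$ has frequencies at least $4\nu_1$, while $\phi_1$ has frequencies at most $2\nu_1$, up to a negligible error. So only the frequencies $\gtrsim\nu_1$ of the coefficients of $T$ contribute. These coefficients belong to $C_*^{N-1}$ in $x$. Using \eqref{wpt} and \eqref{symb}, we get
\[
|\langle w-w_1,T\phi_1\rangle|\lesssim M\lambda^{-1}\cdot M^2x_0\mu^{1-N}\lesssim M^3x_0\mu^{-N}.
\]

\medskip
Inserting these bounds in \eqref{lowid} proves \eqref{low}. The same argument applies at any point of $I$, and with $P_\nu$ replaced by $\nu^{-i}\D^iP_\nu$. If $\nu\le\mu$, the second bound in i) then yields
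\[
|\D^iP_\nu\Phi|\lesssim M\nu^i\big(\nu^{-4}x_0^{-1}\log x_0+\mu^{-N}\big),\qquad i=1,2.
\]
The dyadic sum of these terms satisfies \eqref{meandecay}. It remains to treat $P_{\le\nu_0}u$ for some $\nu_0\approx1$. Apply $P_{\le\nu_0}$ or $\D P_{\le\nu_0}$ to \eqref{rough}. The commutator with $x$ contributes $O(M)$, and $\Phi=O(M\log x)$ for $x\ge2$ by Lemma~\ref{l:growth}. Hence this piece and its derivative are $O(Mx_0^{-1}\log x_0)$.
\end{proof}

\begin{corollary}\label{c:decay}
We have $|u-a1_{x<0}|\lesssim M\langle x\rangle^{-1/2}$ and $\|u\|_{C^{4\eta}}\lesssim M$.
\end{corollary}

\begin{proof}
For $x\le3x_*$ we have $|u'|\lesssim M$, so \eqref{expanded} gives $|xu-\Phi|\lesssim M\Gamma$. Both claims follow there from Lemma~\ref{l:growth}. For $x\ge2x_*$ we use \eqref{wpt} and \eqref{meandecay}. They give the decay, and for $|y|\le1$ they also give
\[
|\Delta^yu|\lesssim M|y|+M\min(\lambda^{-5\eta},\Lambda|y|)\lesssim M|y|^{4\eta}.\qedhere
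\]
\end{proof}

\section{The flux estimate}\label{s:flux}

The preceding estimates give no improvement at the frequency $\lambda(x)$, where the equation is not elliptic. There we use the following weak form of the transport equation $(gw^2)'+3w^2=0$.

\begin{proposition}\label{p:flux}
Let $x_0\ge2x_*$. Let $b\in C_c^\infty(I_0)$ satisfy $|b|\lesssim1$ and $|\D^ib|\lesssim_i1+\ell^{-i}1_{I_1}$, for an interval $I_1\subset I_0$ of length $O(\ell)$. Then
\[
\Big|\int(gb'-3b)(w^\sharp)^2\,dx\Big|\lesssim\big(M^2+\mu^{-1/4}\big)M^2A^2 .
\]
\end{proposition}

\begin{proof}
We call an error \emph{acceptable} if it is bounded by the right-hand side. We will use
\begin{equation}\label{room}
x_0\mu^{4-N}\le x_0\lambda^{0.14-1-\frac\sigma2}A\lesssim\lambda^{-1/3}A .
\end{equation}
The functions $|b|$, $|b'|$ and $\ell|b''|$ are test weights. By \eqref{mean}, \eqref{dir} and \eqref{room}, we may replace $w^\sharp$ by $w$. Define
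\[
\beta=1-\frac\alpha2,\qquad Bw=bw'+\beta b'w .
\]
Since $\mu\ell=\mu^{3/4}$, the difference between $b$ and $P_{\le\mu/8}b$ is negligible and rapidly decaying, with all derivatives. We may thus use either function. With the second, $Bw$ has frequencies at least $3\mu/8$, and we can define
\[
\zeta=\D^{-1}Bw=bw-(1-\beta)\D^{-1}(b'w),\qquad\|\zeta\|_{L^1}\lesssim MA .
\]
Testing \eqref{reg} with $\zeta$ gives
\begin{equation}\label{tested}
\langle xw'-w,\zeta\rangle+\langle m(D)w,Bw\rangle+\langle\cN(\Phi)-\cN(\bP),Bw\rangle+\langle E,\zeta\rangle=0,
\end{equation}
where $E=x\bar u-\bP-\cL_0\bar u-\D_x\cN(\bP)$.

\medskip
i) \emph{The residual.} By \eqref{mean} and Lemma~\ref{l:far}, $|\D^{N-4}E|\lesssim Mx_0$ near $x_0$. Integrating by parts, we get $|\langle E,\zeta\rangle|\lesssim M^2x_0\mu^{4-N}A$. This is acceptable by \eqref{room}.

\medskip
ii) \emph{The scaling term.} We have $\langle xw'-w,\zeta\rangle=-\langle xw,Bw\rangle-2\langle w,\zeta\rangle$. Since $1-2\beta=\sigma$,
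\[
-\langle xw,Bw\rangle=\frac12\int(b+\sigma xb')w^2,\qquad
\langle w,\zeta\rangle=\int bw^2+(1-\beta)\int b'w\,\D^{-1}w .
\]
The last integral is $O(\ell^{-1}\mu^{-1}M^2A^2)$. So, up to an acceptable error, the first term in \eqref{tested} equals
\begin{equation}\label{main1}
\frac12\int(\sigma xb'-3b)w^2 .
\end{equation}

\medskip
iii) \emph{The dispersive term.} Up to a negligible error, we may multiply $w$ by a unit scale cutoff which equals $1$ near $I_0$, truncated to frequencies below $\mu/8$. The resulting function $\tilde w$ has frequencies at least $3\mu/8$, and $\|\tilde w\|_{L^2}\lesssim MA$. By Plancherel's theorem and symmetrization,
\[
\langle m(D)\tilde w,B\tilde w\rangle=\frac1{4\pi^2}\iint p(\xi_1,\xi_2)\,\widehat{b'}(\xi_2-\xi_1)\,\hat{\tilde w}(\xi_1)\overline{\hat{\tilde w}(\xi_2)}\,d\xi_1\,d\xi_2,
\]
where
\[
2p(\xi_1,\xi_2)=\frac{m(\xi_2)\xi_1-m(\xi_1)\xi_2}{\xi_2-\xi_1}+\beta\big(m(\xi_1)+m(\xi_2)\big).
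\]
By the choice of $\beta$, on the diagonal we have $2p=\xi m'-\sigma m=c_0$. The function $2p-c_0$ is symmetric, and it is homogeneous of degree $\sigma$, also when $\alpha=1$. It therefore vanishes to second order on the diagonal. On the support of the integrand, this gives
\[
|2p-c_0|\lesssim\mu^{\sigma-2}|\xi_1-\xi_2|^2 .
\]
Since $\|\widehat{b'''}\|_{L^1}\lesssim\ell^{-3}=\mu^{3/4}$ and $\sigma<1$, Young's inequality shows that the second term in \eqref{tested} equals
\begin{equation}\label{main2}
\frac{c_0}2\int b'w^2
\end{equation}
up to an acceptable error.

\medskip
iv) \emph{The nonlinear far field.} Let
\[
F(x,w)=\int_0^w\big(\Psi_R(x,\bP+z)-\Psi_R(x,\bP)\big)\,dz .
\]
By Lemma~\ref{l:far}, $F_w=\bar Uw+O(Mw^2)$ with $|\bar U|\lesssim M^2\Gamma$, and $|F_x|\lesssim M^2w^2$. The far field contribution to \eqref{tested} is
\[
\int F_w\,Bw=\int\big(b'(\beta wF_w-F)-bF_x\big)=-\frac\sigma2\int b'\bar Uw^2+O(M^4A^2).
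\]
This is acceptable, because $\sigma\Gamma\lesssim1$.

\medskip
v) \emph{The nonlinear near field.} Put $\omega=x_0^{-3/4}+\lambda^{-\frac\sigma2-5\eta}$. By \eqref{wpt}, \eqref{meandecay} and the bounds for $\mathcal D$,
\begin{equation}\label{omega}
|\bar u|+|\bar u'|+|w'|\lesssim M\omega\quad\text{on }I,\qquad\omega^2\mathcal D\lesssim1 .
\end{equation}
Write $S=\delta^y\bP$, $Z=\delta^yw$, $\rho=h|y|^{2-\alpha}$, and
\[
Q(S,Z)=G(S+Z)-G(S)-G'(S)Z .
\]
Then
\[
|Q|+|ZQ_Z|\lesssim M^2\omega^2Z^2,\qquad|Q_S|\lesssim M\omega Z^2 .
\]
By \eqref{weak}, we must estimate $\iint\rho\,Q_Z\,\delta^y(Bw)$.

For the part $bw'$, use the vector field $Y=b(x)\D_x+b(x')\D_{x'}$ in the variables $(x,x')$. We have
\[
YZ=\delta^y(bw')-Z\,\delta^yb,\qquad YS=b(x')\frac{\bar u(x')-S}y+b(x)\frac{S-\bar u(x)}y .
\]
Hence $Q_Z\,\delta^y(bw')=YQ-Q_S\,YS+ZQ_Z\,\delta^yb$. After integrating $YQ$ by parts, we obtain
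\[
\iint\rho\,Q_Z\,\delta^y(bw')=\iint\rho\big(ZQ_Z\,\delta^yb-Q_S\,YS\big)-\big(Y\rho+(b'(x)+b'(x'))\rho\big)Q .
\]
Here $|YS|\lesssim M\omega(|b(x)|+|b(x')|)$. Since $Yy=y\,\delta^yb$, we also have, uniformly in $R$,
\[
|Y\rho|\lesssim\big(|b(x)|+|b(x')|+|\delta^yb|\big)|y|^{2-\alpha}1_{|y|\le1}.
\]
Finally, $|\delta^yb|\le\int_0^1|b'(x+ry)|\,dr$. By \eqref{dir} and \eqref{omega}, every term is
\[
O(M^2\omega^2\cdot M^2A^2\mathcal D)=O(M^4A^2).
\]

For the part $b'w$, write $\delta^y(b'w)=b'(x')Z+w\,\delta^yb'$. The first term is treated as above. The second contributes at most a constant times
\[
M^2\omega^2\iint_{|y|\le1}\frac{|w||\Delta^yw||\Delta^yb'|}{|y|^\alpha}\,dx\,dy
\lesssim M^4\omega^2A^2\int_{|y|\le1}\frac{\min(1,|y|/\ell)}{|y|^\alpha}\,dy\lesssim M^4A^2 .
\]

\medskip
We conclude that the sum of \eqref{main1} and \eqref{main2} is acceptable. By \eqref{g}, this is the desired estimate.
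\end{proof}

We can now close the estimates.

\begin{proposition}\label{p:apriori}
There are $\eps_0,C_0>0$, independent of $R$, $\tau$ and $s$, such that every admissible solution with $\|\Phi\|_X\le\eps_0$ satisfies $\|\Phi\|_X\le C_0|a|$.
\end{proposition}

\begin{proof}
a) We first show that
\begin{equation}\label{Linfty}
M\lesssim\|u\|_{L^\infty}.
\end{equation}
Proposition~\ref{p:high} gives $X_1\lesssim\|u\|_{L^\infty}$. Let $x_1\ge3x_*$ be a large parameter. The suprema defining $X_2$ and $X_3$, when restricted to $x\le x_1+5$, are at most $C(x_1)\|u\|_{L^\infty}$. For $\nu\ge\mu^2$ we have $c_\nu\ge1$, so $|P_\nu\Phi|\lesssim c_\nu\|u\|_{L^\infty}$. By Proposition~\ref{p:low}, it follows that
\[
X_2\le C(x_1)\|u\|_{L^\infty}+C(x_1^{-1}+M^2)M .
\]

To estimate $X_3$, fix $x_2\ge x_1+5$ and write $\ell_2=\ell(x_2)$. Let $\chi_-$ increase from $0$ to $1$ on $[x_1,x_1+1]$. Let $\chi_+$ be a fixed profile, rescaled so that it decreases from $1$ to $0$ on $[x_2-2\ell_2,x_2+2\ell_2]$, with $-\chi_+'\gtrsim\ell_2^{-1}$ for $|x-x_2|\le\ell_2$. Take $b=\lambda^3\chi_-\chi_+$. By \eqref{g},
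\[
gb'-3b=g\lambda^3(\chi_-'+\chi_+').
\]
We decompose $b$ with a partition of unity at unit scale, and apply Proposition~\ref{p:flux} to each piece. This yields
\[
\int g\lambda^3|\chi_+'|(w^\sharp)^2\le C(x_1)\|u\|_{L^\infty}^2+C\big(M^2+\mu(x_1)^{-1/4}\big)M^2\int_{x_1-3}^{x_2+5}\lambda^{\eta-\sigma}\,dx .
\]
Since $dx\approx\lambda^{\sigma-1}d\lambda$, the last integral is $O(\lambda(x_2)^\eta)$. Dividing by $\lambda(x_2)^\eta$, we obtain
\[
X_3\le C(x_1)\|u\|_{L^\infty}+C\big(M+\mu(x_1)^{-1/8}\big)M .
\]
The constants $C$ do not depend on $x_1$. Choosing $x_1$ large and $\eps_0$ small proves \eqref{Linfty}.

\medskip
b) If the proposition fails, there are admissible solutions $\Phi_n$ with $0<M_n\to0$ and $a_n/M_n\to0$. By Lemma~\ref{l:growth} and Proposition~\ref{p:high}, a subsequence of $\Phi_n/M_n$ converges in $C^3_{loc}$ to some $\Phi$. By Corollary~\ref{c:decay}, its derivative satisfies $|u|\lesssim\langle x\rangle^{-1/2}$. The same uniform decay, combined with \eqref{Linfty}, shows that $u\ne0$.

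The nonlinearity is cubic, so the limit solves $xu-\Phi=\cL_0u$. Hence $i\xi\hat u=\beta_\pm e^{-i\Omega}$ on $\pm\xi>0$, for some constants $\beta_\pm$. Since $u\in L^4$, Bernstein's inequality gives
\[
\int\psi(\xi/\nu)\hat u(\xi)\,d\xi=O(\nu^{1/4}),\qquad\psi\in C_c^\infty(\R\setminus\{0\}).
\]
Letting $\nu\to0$ shows that $\beta_\pm=0$. Thus $u$ is a polynomial in $L^4$, so $u=0$. This is a contradiction.
\end{proof}

\section{Existence of the profile and corner formation}\label{s:ex}

\subsection{Solving the regularized equation}
Fix $R$ and $s$, and let $|a|$ be small. For $f\in H^s_R$, set $\mathcal S(f)=\D_x\cN(\Phi_f)$, with $\tau=1$. The admissible solutions of \eqref{reg} correspond to the solutions of
\begin{equation}\label{fp}
f=\tau\mathcal S(f).
\end{equation}

The cutoff $h$ has compact support and vanishes near $y=0$. The function $\Psi_R$ is smooth, and on compact sets its derivatives depend continuously on $\Phi$ in the Lipschitz topology. Let $I_R=[-R-2,R+2]$. By the Moser estimates and Lemma~\ref{l:lin}, the map $\mathcal S:H^s_R\to H^s_R$ is continuous and compact. When $\|\Phi_f\|_X\le\eps_0$, it satisfies
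\[
\|\mathcal S(f)\|_{L^2}\le C_R,\qquad\|\mathcal S(f)\|_{H^s}\le C_{R,s}\big(1+\|u\|_{H^s(I_R)}\big).
\]
The compactness in Lemma~\ref{l:lin} c) also implies that, for every $\delta>0$,
\[
\|u\|_{H^s(I_R)}\le\delta\|f\|_{H^s}+C_{\delta,R,s}\big(\|f\|_{L^2}+|a|\big).
\]
Consequently there is $K=K(R,s)$ such that every solution of \eqref{fp} with $\|\Phi_f\|_X\le\eps_0$ has $\|f\|_{H^s}<K$.

Consider the bounded open set
\[
\mathcal O=\{f\in H^s_R:\ \|\Phi_f\|_X<\eps_0,\ \|f\|_{H^s}<K\}.
\]
If $|a|$ is small, independently of $R$ and $s$, then $0\in\mathcal O$ and $C_0|a|<\eps_0$. By Proposition~\ref{p:apriori} and the choice of $K$, equation \eqref{fp} has no solution on $\D\mathcal O$ for any $\tau\in[0,1]$. The Leray-Schauder degree of $1-\tau\mathcal S$ on $\mathcal O$ is therefore independent of $\tau$, and equals $1$; see \cite[Section 8]{Deimling}. Thus \eqref{reg} has an admissible solution for $\tau=1$, with $\|\Phi\|_X\le C_0|a|$.

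\subsection{Proof of Theorem~\ref{t:profile}}
Let $\Phi_n$ be such solutions, with $R_n,s_n\to\infty$. By Lemma~\ref{l:growth} and Proposition~\ref{p:high}, a subsequence converges in $C^\infty_{loc}$ to a function $\Phi$. We pass to the limit in \eqref{reg} by dominated convergence. In the near field we use the local $C^2$ bounds, and in the far field the uniform Lipschitz bound. The limit solves \eqref{gauge}. It satisfies the bounds of Lemma~\ref{l:growth} and Corollary~\ref{c:decay}, with $M$ replaced by $C_0|a|$.

These bounds ensure that the limit \eqref{renorm} exists when $\alpha=1$. Restoring the terms subtracted in the definition of $U$ and $W$, we find
\[
\cL[\Phi]u=(x+b_1)u-(\Phi+b_2)
\]
for constants $b_1=O(1)$ and $b_2=O(|a|)$. The operator $\cL$ commutes with translations of the graph. Hence $\Phi(\cdot-b_1)+b_2$ solves \eqref{profile}. This proves the theorem for $a_+=0$, with $\gamma=4\eta$.

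For general $a_\pm$, write \eqref{profile} in terms of the point $z=(x,\Phi(x))$ and the unit normal $n$ to the graph:
\[
z\cdot n(z)=\int\frac{n(z)\cdot dz'}{|z-z'|^\alpha}.
\]
For $\alpha>1$ this equation is invariant under rotations. For $\alpha=1$, a small rotation changes the truncation in \eqref{renorm}. This adds to the right-hand side a term $n\cdot e$, where $e$ is a bounded linear combination of the two asymptotic tangent vectors. A translation by $e$ removes that term.

We may therefore rotate the profile with $a_+=0$ and the prescribed corner angle so that its asymptotic slopes become $a_\pm$. All slopes are small, so the curve remains a graph. Since $|a|\approx|a_+-a_-|$, and $e$ has a normal component $O(|a|)$ relative to either asymptote, the stated bounds persist. \qed

\subsection{Proof of Theorem~\ref{t:main}}
Let $\Phi$ be given by Theorem~\ref{t:profile}. For $t<0$, put $r(t)=(-\alpha t)^{1/\alpha}$ and
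\[
\varphi(t,x)=p_2(t)+r(t)\Phi\Big(\frac{x-p_1(t)}{r(t)}\Big),
\]
where
\[
(p_1,p_2)=0\quad\text{if }\alpha>1,\qquad(p_1,p_2)=(t\log|t|-t)(e_1,e_2)\quad\text{if }\alpha=1 .
\]
With $\xi=(x-p_1)/r$ and $\dot r=-r^{1-\alpha}$, we have
\[
\varphi_t=\dot p_2-\dot p_1\Phi'(\xi)+r^{1-\alpha}\big(\xi\Phi'(\xi)-\Phi(\xi)\big).
\]
For $\alpha>1$, scaling gives $\cL[\varphi]\varphi_x=r^{1-\alpha}(\cL[\Phi]\Phi')(\xi)$. For $\alpha=1$, \eqref{renorm} gives
\[
\cL[\varphi]\varphi_x=(\cL[\Phi]\Phi')(\xi)-\big(e_1\Phi'(\xi)-e_2\big)\log r .
\]
In both cases \eqref{profile} shows that $\varphi$ solves \eqref{front} for $t<0$.

As $t\to0$, the quantities $r$, $p_1$ and $p_2$ tend to zero. By Theorem~\ref{t:profile},
\[
|\varphi(t,x)-p_2-\varphi_0(x-p_1)|\lesssim r\log(2+|\xi|),\qquad|\varphi_x(t,x)-\varphi_0'(x-p_1)|\lesssim\langle\xi\rangle^{-1/2}.
\]
Thus $\varphi(t)\to\varphi_0$ locally uniformly, and b) follows. If $a_-\ne a_+$, then $\Phi''(\xi_0)\ne0$ at some point $\xi_0$. Since $\varphi_{xx}(t,p_1+r\xi_0)=r^{-1}\Phi''(\xi_0)$, we obtain c).

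Finally, \eqref{front} is invariant under $(t,x)\to(-t,-x)$. We apply the construction above to the corner $\varphi_0(-x)$ and reflect the result. This defines $\varphi$ for $t>0$ and completes the proof. \qed

\end{document}
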